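\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\inn}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}

\title[Sobolev improving for averages over submanifolds]{Sobolev improving for averages over submanifolds of arbitrary dimension and codimension}
\author{Claude}
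\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a $k$-dimensional submanifold of $\R^n$ whose osculating spaces have constant dimension and fill $\R^n$ at order $d$, and whose non-zero second fundamental forms have rank at least $r$. We show that convolution with a smooth density on it gains $r$ times as many derivatives as convolution with a non-degenerate curve in $\R^d$. In particular, the gain on $L^p$ is $r/p$ for $p>2d-2$. When $r=k$ this is optimal for every $p$, which determines the $L^p$-Sobolev regularity, up to endpoints, of averages over regular minimal surfaces and non-degenerate holomorphic curves. For real analytic submanifolds the gain $r/p$ holds for large $p$ with no assumption on the dimensions of the osculating spaces, and it is optimal for every translation-dilation invariant submanifold. The proof rests on an elementary decoupling inequality for the translates of a homogeneous form.
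\end{abstract}

\maketitle

\section{Introduction}

Let $1\le k<n$, let $\Gamma\colon U\to\R^n$ be a smooth embedding of an open set $U\subseteq\R^k$ and let $\chi\in C_c^\infty(U)$. We are concerned with the number of derivatives gained on $L^p(\R^n)$ by
\[
A_\Gamma f(x):=\int f(x-\Gamma(t))\chi(t)\ud t=\mu*f(x).
\]
For curves the answer is known, up to endpoints. Our aim is to treat all dimensions $k$.

The hypotheses are expressed through the phases $\phi_\xi(t):=\inn{\Gamma(t)}{\xi}$. The \emph{osculating spaces} of $\Gamma$ are $T^j(t):=\mathrm{span}\{\partial^\alpha\Gamma(t):1\le|\alpha|\le j\}$, with $T^0(t):=\{0\}$, and its spaces of \emph{fundamental forms} are
\[
\cF_j(t):=\Big\{v\mapsto\tfrac1{j!}\,\partial_v^j\phi_\xi(t)\ :\ \xi\perp T^{j-1}(t)\Big\}.
\]
Thus $\cF_j(t)$ consists of homogeneous polynomials of degree $j$ on $\R^k$. We call $\Gamma$ \emph{regular of order $d$} if each $\dim T^j(t)$ is independent of $t$ and $T^{d-1}(t)\ne T^d(t)=\R^n$. For $1\le r\le k$, we say that $\Gamma$ has \emph{rank at least $r$} at $t$ if every non-zero quadratic form in $\cF_2(t)$ has rank at least $r$. Let $P_\lambda$ be a smooth Littlewood--Paley projection to frequencies $|\xi|\sim\lambda$.

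\begin{theorem}\label{main}
Suppose $\Gamma$ is regular of order $d$ and has rank at least $r$ at every point. Then $|\hat\mu(\xi)|\lesssim|\xi|^{-r/d}$ and, for $2d-2<p<\infty$,
\begin{equation}\label{dyadic}
\|P_\lambda A_\Gamma f\|_{L^p(\R^n)}\lesssim\lambda^{-r/p}\|f\|_{L^p(\R^n)},\qquad\lambda\ge1.
\end{equation}
The operator $A_\Gamma$ maps $L^p(\R^n)$ to $L^p_\alpha(\R^n)$ whenever $2\le p<\infty$ and
\begin{equation}\label{range}
\alpha<r\cdot\min\Big\{\frac1d\Big(\frac12+\frac1p\Big),\frac1p\Big\}.
\end{equation}
It maps $L^p(\R^n)$ to $L^p_{r/p}(\R^n)$ if $p>4d-6$, and also if $r=k$ and $p>2d-2$.
\end{theorem}

For analytic submanifolds and large $p$, regularity can be dropped and the rank may degenerate on a null set.

\begin{theorem}\label{analytic}
Suppose $U$ is connected, $\Gamma$ is real analytic and $\Gamma(U)$ lies in no affine hyperplane. If $\Gamma$ has rank at least $r$ at almost every point, then \eqref{dyadic} holds and $A_\Gamma\colon L^p(\R^n)\to L^p_{r/p}(\R^n)$ for all sufficiently large finite $p$.
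\end{theorem}

These estimates are to be compared with the following necessary conditions.

\begin{proposition}\label{nec}
Suppose $\chi\ge0$ is not identically zero and $A_\Gamma\colon L^p\to L^p_\alpha$ for some $2\le p<\infty$.
\begin{enumerate}[a)]
\item If a linear surjection $\R^n\to\R^m$ maps $\Gamma(U)$ into a submanifold of dimension $\sigma<m$, then $\alpha\le\sigma/p$. In particular, $\alpha\le k/p$.
\item If $\Gamma$ is regular of order $d$, then $\alpha\le\frac kd(\frac12+\frac1p)$.
\end{enumerate}
\end{proposition}

A non-degenerate curve has $k=r=1$ and $d=n$. In that case Theorem~\ref{main} is the conjecture of Beltran, Guo, Hickman and Seeger \cite{BGHS}, who proved it for $n=4$. The case $n=3$ follows from the work of Pramanik and Seeger \cite{PS} and Bourgain and Demeter \cite{BD}, and Ko, Lee and Oh \cite{KLO} proved the conjecture for all $n$. The local smoothing and maximal problems for curves have since been solved too \cite{GMO,GOS}.

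Less is known when $k\ge2$. Gressman \cite{Gressman} obtained regularity estimates under homogeneity and rank conditions, and Greenblatt \cite{Greenblatt} found the optimal gain near $p=2$ for a class of surfaces of any codimension. In the setting of Theorem~\ref{main}, interpolating the Fourier decay with the trivial $L^\infty$ bound gives only $2r/(dp)$ derivatives, and slicing $\Gamma$ into curves gives at most $1/p$. To our knowledge the theorem is new whenever $r\ge2$ and $d\ge3$.

The proof has two parts. The first is an induction on the order of vanishing of the phase, as in \cite{KLO}, together with the device from \cite{PS} of approximating a cone by cylinders one scale at a time. The cylinders lie over the manifold of translates of a form $F\in\cF_j(t)$. This form may be singular, and nothing is assumed about it beyond the rank of its quadratic derivatives. The second part is a decoupling inequality for such manifolds, Theorem~\ref{decoupling}. It combines a broad--narrow argument in the style of Bourgain and Guth \cite{BG} with a single high--low splitting in the style of Guth, Maldague and Wang \cite{GMW}. The geometric input is that every set containing no transverse tuple has codimension at least $r$. The decoupling theorems of \cite{BD,BDG} are not used, so we also obtain an elementary proof of the theorem for curves.

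We do not determine the optimal gain for every submanifold. The rank $r$ can be smaller than the least $\sigma$ in Proposition~\ref{nec}. For a generic two-dimensional surface in $\R^n$ with $n\ge5$ these numbers are $1$ and $2$, and our argument does not decide whether $2/p$ is attained.

\subsection{Corollaries} Proposition~\ref{nec} shows that the theorems are optimal in two general situations.
\medskip

\noindent\emph{Submanifolds of full rank.} If $r=k$, then the right-hand side of \eqref{range} cannot be increased for any $p$. The second fundamental forms of a minimal submanifold are trace free, so it has rank at least $2$. On a minimal surface the phases are harmonic in conformal coordinates. Hence $\dim\cF_j\le2$, and Lemma~\ref{cartan} shows that a regular minimal surface has order $\lceil n/2\rceil$.

\begin{corollary}\label{minimal}
Let $\Gamma$ parametrise a regular minimal surface in $\R^n$ and put $d:=\lceil n/2\rceil$. Then $A_\Gamma\colon L^p\to L^p_{2/p}$ for $2d-2<p<\infty$, and $A_\Gamma\colon L^p\to L^p_\alpha$ for $2\le p\le2d-2$ and $\alpha<\frac2d(\frac12+\frac1p)$. Neither exponent can be increased. For a connected minimal surface which lies in no hyperplane, regular or not, the first bound holds for large $p$.
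\end{corollary}

Holomorphic curves in $\mathbb C^d$ with non-vanishing Wronskian are regular minimal surfaces, so they are included.
\medskip

\noindent\emph{Translation-dilation invariant submanifolds.} Suppose the components of $\Gamma$ are linearly independent homogeneous polynomials of positive degree, which include $t_1,\dots,t_k$ and whose span is translation invariant modulo constants. Then $\Gamma$ is regular, of order equal to the top degree $d$. Let $r$ be the least rank of a non-zero quadratic form in the span. Projecting onto that form and the $r$ linear forms on which it depends gives $\sigma=r$ in Proposition~\ref{nec}.

\begin{corollary}
For such $\Gamma$ and $2d-2<p<\infty$, the estimate \eqref{dyadic} holds and the exponent $r/p$ is optimal.
\end{corollary}

By Lemma~\ref{cartan}, the fundamental forms of any regular submanifold at a point are those of a submanifold of this kind. So no exponent better than $r/p$ can be deduced from the fundamental forms alone.
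\medskip

\noindent\emph{Sums of sets.} Let $\nu$ be an $s$-dimensional Frostman measure. Then $\|P_\lambda\nu\|_{p'}\lesssim\lambda^{(n-s)/p}$, so the dual of \eqref{dyadic} gives $\mu*\nu\in L^{p'}$ if $s>n-r$.

\begin{corollary}
Let $\Gamma$ be as in Theorem~\ref{main} or Theorem~\ref{analytic}. If $E\subseteq\R^n$ is a Borel set of Hausdorff dimension greater than $n-r$, then $E+\Gamma(U)$ has positive Lebesgue measure.
\end{corollary}

\subsection*{Outline of the paper}
\begin{itemize}
\item In \S\ref{sec:model} we set up classes of submanifolds which are stable under rescaling.
\item In \S\ref{sec:nec} we prove Proposition~\ref{nec}.
\item In \S\S\ref{sec:red}--\ref{sec:proof} we deduce Theorem~\ref{main} from the decoupling inequality, which is proved in \S\ref{sec:dec}.
\item In \S\ref{sec:analytic} we prove Theorem~\ref{analytic}.
\item The appendix contains the passage from \eqref{dyadic} to endpoint Sobolev bounds.
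\end{itemize}

\subsection*{Notational conventions}
We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, and $A\sim B$ if $A\lesssim B\lesssim A$. Constants may always depend on $n$, $d$ and $p$. The $L^p$ multiplier norm is $\|\cdot\|_{M^p}$, and $\avg$ is the mean over a finite set. Spaces of polynomials carry the Euclidean norm of the coefficients. Cubes are closed.

\section{Model classes and rescaling}\label{sec:model}

The following fact goes back to Cartan; see \cite{GH}.

\begin{lemma}\label{cartan}
If $\Gamma$ is regular, $j\ge2$, $F\in\cF_j(s)$ and $v\in\R^k$, then $\partial_vF\in\cF_{j-1}(s)$.
\end{lemma}

\begin{proof}
Let $F$ arise from $\xi\perp T^{j-1}(s)$. The orthogonal projection $\xi(u)$ of $\xi$ onto $T^{j-1}(u)^\perp$ is smooth in $u$. Differentiating $\inn{\partial^\alpha\Gamma(u)}{\xi(u)}=0$ gives
\[
\inn{\partial^\alpha\Gamma(s)}{-\partial_v\xi(s)}=\inn{\partial^\alpha\partial_v\Gamma(s)}{\xi},\qquad1\le|\alpha|\le j-1.
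\]
The right-hand side vanishes if $|\alpha|\le j-2$ and equals $\partial^\alpha\partial_vF$ if $|\alpha|=j-1$. So $\partial_vF$ arises from $-\partial_v\xi(s)$.
\end{proof}

From now on $r$ is fixed. The rank condition is quantified as follows.

\begin{definition}
Let $0<\theta\le1$. A quadratic form is \emph{$\theta$-admissible} if its $r$th singular value is at least $\theta$ times its largest. A form $F$ of degree $J\ge2$ is $\theta$-admissible if all the quadratic forms $\partial_{v_1}\cdots\partial_{v_{J-2}}F$ are. A regular map $\Gamma$ is $\theta$-admissible if every element of every $\cF_2(t)$ is.
\end{definition}

By Lemma~\ref{cartan}, all fundamental forms of degree at least $2$ of a $\theta$-admissible map are $\theta$-admissible. For a non-zero $\theta$-admissible form $F$ of degree $J$,
\begin{equation}\label{gradrank}
\text{the linear map $w\mapsto\partial_wF$ has $r$ singular values which are $\gtrsim\theta|F|$.}
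\end{equation}
Indeed, choose a unit vector $v$ with $|F(v)|\gtrsim|F|$. Then $Q:=\partial_v^{J-2}F$ satisfies $|Q|\gtrsim|F|$ and $|\partial_wQ|\lesssim|\partial_wF|$.

\begin{definition}
A \emph{model class} is a compact subset $\fG$ of $C^\infty([-2,2]^k;\R^n)$ whose members are regular immersions of order $d$, all with the same dimensions $\dim T^j$.
\end{definition}

On a model class the spaces $T^j(t)$ depend continuously on $(\Gamma,t)$. By compactness we have, uniformly in $\Gamma$ and $t$,
\begin{equation}\label{normeq}
\dist\big(\xi,T^j(t)^\perp\big)\sim\sum_{1\le|\alpha|\le j}|\partial^\alpha\phi_\xi(t)|,\qquad1\le j\le d.
\end{equation}
Let $V_j(s)$ be the orthogonal complement of $T^{j-1}(s)$ in $T^j(s)$, and let $E_j(s)$ be the orthogonal projection onto it. Passing to the form of degree $j$ is an isomorphism $V_j(s)\to\cF_j(s)$. For $s\in[-\frac32,\frac32]^k$ and $0<\rho\le\frac14$ put
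\[
D_{s,\rho}:=\sum_{j=1}^d\rho^jE_j(s),\qquad\Gamma_{s,\rho}(t):=D_{s,\rho}^{-1}\big(\Gamma(s+\rho t)-\Gamma(s)\big).
\]
If $\Gamma$ is $\theta$-admissible, then so is $\Gamma_{s,\rho}$.

\begin{lemma}\label{rescale}
For each model class $\fG$ there is a model class $\fG'$ containing all $\Gamma_{s,\rho}$ with $\Gamma\in\fG$.
\end{lemma}

\begin{proof}
Since $E_j(s)$ annihilates $T^{j-1}(s)$, Taylor's formula gives
\[
\Gamma_{s,\rho}(t)=\sum_{j=1}^d\int_0^1\frac{(1-h)^{j-1}}{(j-1)!}\,E_j(s)\,D^j\Gamma(s+h\rho t)[t,\dots,t]\ud h.
\]
This is continuous in $(\Gamma,s,\rho)$ up to $\rho=0$, so its range $\fG'$ is compact. For $\rho>0$ the dimensions of the osculating spaces are unchanged. The phases of $\Gamma_{s,0}$ form the space $\bigoplus_j\cF_j(s)$, so the dimensions are unchanged at $t=0$. By Lemma~\ref{cartan} this space is translation invariant modulo constants, so they are the same at every $t$.
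\end{proof}

\section{Necessary conditions}\label{sec:nec}

The hypothesis of Proposition~\ref{nec} implies that $\|A_\Gamma f\|_p\lesssim\lambda^{-\alpha}\|f\|_p$ if $\hat f$ is supported where $|\xi|\sim\lambda$.

\subsection{The dimensional constraint}
We may assume that the surjection is an orthogonal projection. The image $\mu'$ of $\mu$ is a non-zero singular measure on $\R^m$. By de Leeuw's theorem on restricting multipliers to subspaces \cite{deLeeuw} and duality, convolution with $P_\lambda\mu'$ has norm $O(\lambda^{-\alpha})$ on $L^{p'}(\R^m)$. Testing on a bump of width $\lambda^{-1}$ gives $\|P_\lambda\mu'\|_{p'}\lesssim\lambda^{m/p-\alpha}$.

The function $P_\lambda\mu'$ decays rapidly off the $\lambda^{\varepsilon-1}$-neighbourhood of $\supp\mu'$, and this neighbourhood has measure $O(\lambda^{(\varepsilon-1)(m-\sigma)})$. H\"older's inequality yields $\|P_\lambda\mu'\|_1\lesssim_\varepsilon\lambda^{\sigma/p-\alpha+m\varepsilon}$. If $\alpha>\sigma/p$, then $\mu'\in L^1$, a contradiction.

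\subsection{The Fourier decay constraint}
We use a variant of the random example in \cite[\S3]{BGHS}, which goes back to Wolff \cite{Wolff}. Put $\rho:=(c/\lambda)^{1/d}$, where $c$ is a small constant and $\lambda$ is large. In a ball on which $\chi\gtrsim1$ choose $\sim\rho^{-k}$ points $s_\nu$ which are $\rho$-separated, and choose $\xi_\nu\perp T^{d-1}(s_\nu)$ with $|\xi_\nu|=\lambda$. Let $\psi\ge0$ be a band-limited Schwartz function with $\psi\ge1$ on the ball of radius $2$, and set
\[
f_\nu(x):=e^{i\inn{x+\Gamma(s_\nu)}{\xi_\nu}}\psi\big(\rho^{-1}(x+\Gamma(s_\nu))\big).
\]
These functions have frequencies of size $\lambda$, and $\|\sum_\nu|f_\nu|\|_p\lesssim\rho^{(n-k)/p}$. We have
\[
|A_\Gamma f_\nu(x)|=\Big|\int e^{-i(\phi_{\xi_\nu}(t)-\phi_{\xi_\nu}(s_\nu))}\psi\big(\rho^{-1}(x-\Gamma(t)+\Gamma(s_\nu))\big)\chi(t)\ud t\Big|.
\]
Let $|x|\le\rho$. Without the exponential the integral is $\gtrsim\rho^k$. The phase is $O(c|t-s_\nu|^d/\rho^d)$, so the exponential changes the integral by $O(c\rho^k)$. Hence $|A_\Gamma f_\nu(x)|\gtrsim\rho^k$. Khinchine's inequality applied to $\sum_\nu\pm f_\nu$ gives
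\[
\rho^{k/2+n/p}\lesssim\lambda^{-\alpha}\rho^{(n-k)/p},
\]
and therefore $\alpha\le\frac kd(\frac12+\frac1p)$. This proves Proposition~\ref{nec}.

\section{Initial reductions and auxiliary results}\label{sec:red}

\subsection{Reduction to a multiplier estimate}
Given $\Gamma$ in a model class, $\lambda\ge1$ and a symbol $a\in C_c^\infty(\R^n\times\R^k)$ supported in $\R^n\times[-1,1]^k$, define
\[
m[a](\xi):=\int e^{-i\phi_\xi(t)}a(\xi/\lambda,t)\ud t.
\]
Throughout, $\omega$ stands for $\xi/\lambda$. If $a$ lies in a bounded subset of $C_c^\infty$, then
\begin{equation}\label{trivial}
\|m[a]\|_{M^p}\lesssim1,\qquad1\le p\le\infty,
\end{equation}
since the Fourier transforms of the $a(\cdot,t)$ are bounded in $L^1$. We say that $a$ has \emph{type $J$ with constant $c$} if
\[
\sum_{1\le|\alpha|\le J}|\partial^\alpha\phi_\omega(t)|\ge c\qquad\text{for all }(\omega,t)\in\supp a.
\]

\begin{theorem}\label{multiplier}
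Let $\fG$ be a model class, $\mathfrak A$ a bounded set of symbols, $c>0$ and $1\le J\le d$. Let $2\le p<\infty$ with $p>2J-2$. If $\Gamma\in\fG$ is $\theta$-admissible and $a\in\mathfrak A$ has type $J$ with constant $c$, then
\begin{equation}\label{goal}
\|m[a]\|_\infty\le B(\theta)\lambda^{-r/J}\qquad\text{and}\qquad\|m[a]\|_{M^p}\le B(\theta)\lambda^{-r/p}.
\end{equation}
Here $B(\theta)$ depends only on $\theta$, $\fG$, $\mathfrak A$, $c$ and $p$. If $p\ge2kd^2$, then $B(\theta)=O(\theta^{-C})$ for some $C$.
\end{theorem}

The last assertion is needed only for Theorem~\ref{analytic}.

\begin{proof}[Proof of Theorem~\ref{main} given Theorem~\ref{multiplier}]
After a partition of unity and an affine change of parameter, $\Gamma$ is defined on $[-2,2]^k$ and $\supp\chi\subseteq[-1,1]^k$. Then $\{\Gamma\}$ is a model class and, by compactness, $\Gamma$ is $\theta$-admissible for some $\theta>0$. The symbol of $P_\lambda A_\Gamma$ has type $d$, so \eqref{goal} gives the Fourier decay and \eqref{dyadic}. Interpolating between $p=2$ and $p>2d-2$, and summing over dyadic $\lambda$, gives \eqref{range}. The endpoint bounds follow from Proposition~\ref{endpoint}.
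\end{proof}

\subsection{A decoupling inequality for the translates of a form}
Let $\cP_j$ be the space of polynomials of degree at most $j$ on $\R^k$, modulo constants. To a form $F$ of degree $j+1$ we associate the map
\[
N_F\colon\R^k\to\cP_j,\qquad N_F(u):=F(\,\cdot-u)-F.
\]
For dyadic $h\le1$ let $\cD(h)$ be the set of dyadic subcubes of $Q_0:=[0,1]^k$ of side $h$. Whenever functions $g_\tau$ are attached to the dyadic cubes of some fixed side, we write $g_\pi:=\avg_{\tau\subseteq\pi}g_\tau$ for larger dyadic cubes $\pi$.

\begin{theorem}\label{decoupling}
Let $j\ge2$ and $2j<p<\infty$. There is an exponent $\beta>rj$, and for each $0<\theta\le1$ a dyadic number $\kappa=\kappa(\theta)\le\frac12$, with the following property. Let $F$ be a $\theta$-admissible form of degree $j+1$ with $|F|=1$. Then there are weights $c_K\ge0$, indexed by dyadic $2\le K\le\kappa^{-1}$, such that $\sum_Kc_KK^\beta\le1$ and
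\begin{equation}\label{onestep}
\|g_{Q_0}\|_p^p\le\sum_Kc_K\avg_{\pi\in\cD(1/K)}\|g_\pi\|_p^p.
\end{equation}
This holds for all Schwartz functions $(g_\tau)_{\tau\in\cD(\kappa)}$ on $\R^n$ for which some linear map $L\colon\R^n\to\cP_j$ sends each $\supp\hat g_\tau$ into the $\kappa$-neighbourhood of $N_F(\tau)$. If $p>2rj^2$, one may take $\kappa\gtrsim\theta^C$.
\end{theorem}

The exponent $\beta$ is not optimal. The strict inequality $\beta>rj$ is all that will be used.

\section{The proof of Theorem~\ref{multiplier}}\label{sec:proof}

\subsection{Preliminaries}
In this section the constants in $\lesssim$ and $O(\cdot)$ are independent of $\theta$, and of the parameter $\delta$ introduced below. We write $\lessapprox$ when we allow a factor with the properties claimed for $B(\theta)$.

We argue by induction on $J$, proving the theorem for all $\fG$, $\mathfrak A$ and $c$ at once. For $J=1$ the first bound in \eqref{goal} follows by integration by parts. For $J\le2$ the second bound follows by interpolating the first with \eqref{trivial}. So let $J\ge2$. By \eqref{trivial} we may assume that $\lambda$ is large.

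By a partition of unity we may assume that $\supp a$ has small diameter, depending on $\fG$, $\mathfrak A$ and $c$. Expand $a$ in a Fourier series in $\omega$:
\[
a(\omega,t)=\sum_{\nu\in\Z^n}e^{i\inn{\nu}{\omega}}b(\omega)\chi_\nu(t).
\]
Here $b$ is a bump function of small support, and the functions $(1+|\nu|)^{n+1}\chi_\nu$ lie in a bounded set. The exponentials do not affect multiplier norms. After halving $c$, we may therefore assume that $a(\omega,t)=b(\omega)\chi(t)$.

\subsection{Decomposition of the symbol}
Fix $\eta\in C_c^\infty([-2,2])$ equal to $1$ on $[-1,1]$. For dyadic $\rho$ put
\[
\eta_\rho(\omega,t):=\prod_{1\le|\alpha|<J}\eta\big(\rho^{|\alpha|-J}\partial^\alpha\phi_\omega(t)\big).
\]
The symbol $(1-\eta_{1/4})a$ has type $J-1$, so it is covered by the induction hypothesis. Let $\rho_\lambda$ be the least dyadic number which is at least $\lambda^{-1/J}$. Then
\[
\eta_{1/4}=\sum_{\rho_\lambda\le\rho\le1/4}\zeta_\rho,\qquad\text{where }\zeta_{\rho_\lambda}:=\eta_{\rho_\lambda}\text{ and }\zeta_\rho:=\eta_\rho-\eta_{\rho/2}\text{ for }\rho>\rho_\lambda.
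\]
Fix $\vartheta\in C_c^\infty([-1,1]^k)$ whose integer translates sum to $1$. For a dyadic cube $\tau\subset\R^k$ with side $\rho$ and centre $s_\tau$, define
\[
m_{\rho,\tau}(\xi):=b(\omega)\int e^{-i\phi_\xi(t)}\zeta_\rho(\omega,t)\,\vartheta\big(\rho^{-1}(t-s_\tau)\big)\chi(t)\ud t.
\]
It remains to estimate $\sum_\rho\sum_\tau m_{\rho,\tau}$. If $b(\omega)\ne0$ and the integrand is non-zero for some $t$, then $s_\tau\in[-\frac54,\frac54]^k$ and Taylor expansion about $t$ gives
\begin{equation}\label{plank}
|\partial^\alpha\phi_\omega(s_\tau)|\lesssim\rho^{J-|\alpha|},\qquad1\le|\alpha|\le d.
\end{equation}
(For $|\alpha|\ge J$ this is trivial.)

\subsection{Estimating the localised pieces}

\begin{lemma}\label{pieces}
We have $\|m_{\rho,\tau}\|_\infty\lessapprox\rho^k(\lambda\rho^J)^{-r/(J-1)}$ and $\|m_{\rho,\tau}\|_{M^p}\lessapprox\rho^k(\lambda\rho^J)^{-r/p}$.
\end{lemma}

\begin{proof}
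Write $s:=s_\tau$, $\tilde\lambda:=\lambda\rho^J\ge1$ and $\tilde\omega:=D_{s,\rho}\xi/\tilde\lambda$. Let $\tilde\phi$ denote the phases of $\Gamma_{s,\rho}\in\fG'$. Then
\[
\partial^\alpha\tilde\phi_{\tilde\omega}(t)=\rho^{|\alpha|-J}\partial^\alpha\phi_\omega(s+\rho t),\qquad|\alpha|\ge1.
\]
By \eqref{plank}, and \eqref{normeq} for $\fG'$ with $j=d$, we have $|\tilde\omega|\le C$ for all $\omega$ which contribute. Changing variables,
\[
m_{\rho,\tau}(\xi)=\rho^ke^{-i\phi_\xi(s)}b(\omega)\,\tilde m[\tilde a](D_{s,\rho}\xi),
\]
where $\tilde m$ is formed with $\Gamma_{s,\rho}$ and $\tilde\lambda$. For $\rho>\rho_\lambda$ the symbol is
\[
\tilde a(\tilde\omega,t)=\eta(|\tilde\omega|/C)\,\vartheta(t)\chi(s+\rho t)\Big[\prod_{1\le|\alpha|<J}\eta\big(\partial^\alpha\tilde\phi_{\tilde\omega}(t)\big)-\prod_{1\le|\alpha|<J}\eta\big(2^{J-|\alpha|}\partial^\alpha\tilde\phi_{\tilde\omega}(t)\big)\Big].
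\]
These symbols lie in a bounded set and have type $J-1$ with constant $2^{-J}$, so the induction hypothesis applies. For $\rho=\rho_\lambda$ the second product is absent, but then $\tilde\lambda\sim1$ and \eqref{trivial} suffices.
\end{proof}

\subsection{Fourier localisation and decoupling}
Put $j:=J-1$. Let $\delta$ be a dyadic number comparable to a sufficiently small multiple of $\min\{\theta,\kappa\}$. Here $\kappa$ is given by Theorem~\ref{decoupling} if $J\ge3$, and $\kappa:=1$ if $J=2$. Thus $\delta^{-1}\lessapprox1$. There are $O(\delta^{-k})$ pieces with $\rho>\delta$, and Lemma~\ref{pieces} shows that their sum satisfies \eqref{goal}. We assume from now on that $\rho\le\delta$.

Split the $\omega$-support by a partition of unity into $O(\delta^{-n})$ bumps $b_1$ adapted to $\delta$-balls. Group the cubes $\tau$ according to the $O(\delta^{-k})$ dyadic cubes $Q$ of side $\delta$ containing them. It suffices to consider one bump and one cube at a time. Fix these, and write $m_\tau:=b_1(\omega)m_{\rho,\tau}$ for $\tau\subseteq Q$.

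We may assume that some $m_\tau$ is non-zero. Then there is a point $(\omega_1,t_1)\in\supp a$ with $\omega_1\in\supp b_1$ and $\dist(t_1,Q)\lesssim\delta$, at which the derivatives of $\phi_{\omega_1}$ of orders $1$ to $j$ are $O(\delta)$. By \eqref{normeq}, $\omega_1$ lies within $O(\delta)$ of a vector orthogonal to $T^j(t_1)$. Let $F\in\cF_J(t_1)$ be the form arising from this vector. It is $\theta$-admissible, and the type condition gives $|F|\sim1$. Moreover,
\begin{equation}\label{top}
|\partial^\alpha\phi_\omega(t)-\partial^\alpha F|\lesssim\delta\qquad\text{for }|\alpha|=J,\quad t\in Q,\quad|\omega-\omega_1|\le4\delta.
\end{equation}

Let $b_2$ be a bump function adapted to the ball $|\omega-\omega_1|\le4\delta$ and equal to $1$ on $\supp b_1$. Define
\[
\psi_\tau(\xi):=b_2(\omega)\prod_{|\alpha|=j}\eta\big(\partial^\alpha\phi_\omega(s_\tau)/(C\rho)\big).
\]
If $C$ is large, then $\psi_\tau=1$ on $\supp m_\tau$, by \eqref{plank}.

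\begin{lemma}\label{overlap}
Each $\xi$ lies in the support of $\lessapprox\rho^{r-k}$ of the $\psi_\tau$, and
\[
\sum_{\tau\subseteq Q}\|\psi_\tau(D)f\|_p^p\lessapprox\rho^{r-k}\|f\|_p^p.
\]
\end{lemma}

\begin{proof}
Fix $\omega\in\supp b_2$ and put $G(t):=(\partial^\alpha\phi_\omega(t))_{|\alpha|=j}$. By \eqref{gradrank}, \eqref{top} and $\delta\ll\theta$, there is an $r$-dimensional subspace $W$ such that $|G(t)-G(t')|\gtrsim\theta|t-t'|$ whenever $t,t'\in Q$ and $t-t'\in W$. So $\{t\in Q:|G(t)|\lesssim\rho\}$ has measure $O((\rho/\theta)^r)$. This set contains every $\tau$ with $\xi\in\supp\psi_\tau$, which proves the first claim.

The second claim follows for $p=2$ by Plancherel's theorem. Each factor of $\psi_\tau$ is a bump function composed with an affine map, so $\|\psi_\tau\|_{M^\infty}\lesssim1$. Now interpolate.
\end{proof}

\begin{lemma}\label{iterate}
Suppose $J\ge3$. If $f$ is a Schwartz function and $g_\tau:=m_\tau(D)f$, then
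\[
\Big\|\avg_{\tau\subseteq Q}g_\tau\Big\|_p^p\lessapprox\rho^\beta\avg_{\tau\subseteq Q}\|g_\tau\|_p^p.
\]
\end{lemma}

\begin{proof}
For dyadic $\rho\le h\le\delta$ let $S(h)$ be the mean of $\|g_\pi\|_p^p$ over the dyadic cubes $\pi\subseteq Q$ of side $h$. We claim that
\begin{equation}\label{recursion}
S(h)\le\sum_Kc_KS(h/K)\qquad\text{if }h\ge\rho/\delta,
\end{equation}
where the $c_K$ are the weights associated with $F/|F|$.

Let $\pi=s+hQ_0$ be such a cube and put $\Psi_\xi(t):=h^{-J}\phi_\omega(s+ht)$. Let $L\xi\in\cP_j$ be the Taylor polynomial of $\Psi_\xi$ of degree $j$ at the origin. The map $L$ is linear. Suppose that $\tau\subseteq\pi$ and $\xi\in\supp m_\tau$, and write $s_\tau=s+hu$.

By \eqref{plank}, the derivatives of $\Psi_\xi$ of orders $1$ to $j$ at $u$ are $O(\rho/h)=O(\delta)$. Those of $F(\,\cdot-u)$ vanish there. By \eqref{top}, the derivatives of order $J$ of $\Psi_\xi-F(\,\cdot-u)$ are $O(\delta)$ on $Q_0$. Integrating from $u$ to $0$, we obtain
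\[
L\xi=N_F(u)+O(\delta).
\]
Since $\delta\ll\kappa$, we have $\kappa h\ge\rho$. Theorem~\ref{decoupling} therefore applies, with the map $L/|F|$, to the averages of the $g_\tau$ over the subcubes of $\pi$ of side $\kappa h$. Taking the mean over $\pi$ gives \eqref{recursion}.

It follows that $S(h)\le(\rho/(\delta h))^\beta S(\rho)$ for all $h$. Indeed, for $h<\rho/\delta$ this holds by Jensen's inequality. For larger $h$ it follows by induction from \eqref{recursion} and $\sum_Kc_KK^\beta\le1$. Now take $h=\delta$.
\end{proof}

\subsection{Putting everything together}
By Lemmas~\ref{pieces} and~\ref{overlap},
\[
\Big\|\sum_{\tau\subseteq Q}m_\tau\Big\|_\infty\lessapprox\rho^r(\lambda\rho^J)^{-r/(J-1)}=(\lambda\rho)^{-r/(J-1)}.
\]
The sum of the right-hand side over dyadic $\rho\ge\lambda^{-1/J}$ is $O(\lambda^{-r/J})$. This proves the first bound in \eqref{goal}.

For the second bound we may assume $J\ge3$. Lemma~\ref{pieces} gives $\|g_\tau\|_p\lessapprox\rho^k(\lambda\rho^J)^{-r/p}\|\psi_\tau(D)f\|_p$. There are $(\delta/\rho)^k$ cubes $\tau\subseteq Q$, so Lemmas~\ref{iterate} and~\ref{overlap} yield
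\[
\Big\|\sum_{\tau\subseteq Q}g_\tau\Big\|_p^p\lessapprox\rho^{-kp+\beta+k}\sum_{\tau\subseteq Q}\|g_\tau\|_p^p\lessapprox\rho^{\beta+r}(\lambda\rho^J)^{-r}\|f\|_p^p=\lambda^{-r}\rho^{\beta-rj}\|f\|_p^p.
\]
Since $\beta>rj$, the $p$th roots are summable over dyadic $\rho$. This closes the induction and proves Theorem~\ref{multiplier}.

\section{Proof of the decoupling inequality}\label{sec:dec}

In this section $F$ is a $\theta$-admissible form of degree $j+1\ge3$ with $|F|=1$, and $N:=N_F$. Note that \eqref{gradrank} applies to every non-zero derivative of $F$ of degree at least $2$.

\subsection{Geometric observations}

\begin{lemma}\label{null}
The real algebraic set $Z:=\{v\in\R^k:\partial_v^{j-1}F=0\}$ has dimension at most $k-r$.
\end{lemma}

\begin{proof}
The set $Z$ is the union of the semialgebraic sets
\[
Z_i:=\{v:\partial_v^iF\ne0,\ \partial_v^{i+1}F=0\},\qquad0\le i\le j-2.
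\]
Let $w$ be tangent at $v$ to a smooth submanifold contained in $Z_i$. Differentiating the identity $\partial_v^{i+1}F=0$ with respect to $v$ in the direction $w$ gives $\partial_w(\partial_v^iF)=0$. By \eqref{gradrank} applied to $\partial_v^iF$, such $w$ lie in a subspace of codimension at least $r$.
\end{proof}

Call $(u_1,\dots,u_j)\in(\R^k)^j$ \emph{transverse} if the map $(u_1,\dots,u_j)\mapsto\sum_iN(u_i)$ has a differential of rank at least $rj$ there. Equivalently, the polynomials $(\partial_wF)(\,\cdot-u_i)$, with $w\in\R^k$ and $1\le i\le j$, span a subspace of $\cP_j$ of dimension at least $rj$.

\begin{lemma}\label{transverse}
If $S\subseteq\R^k$ and $S^j$ contains no transverse tuple, then $S$ lies in a real algebraic set of dimension at most $k-r$.
\end{lemma}

\begin{proof}
Let $Y$ be the real Zariski closure of $S$. The non-transverse tuples form an algebraic set. Taking closures in one variable at a time shows that $Y^j$ contains no transverse tuple.

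Suppose $\dim Y>k-r$. By Lemma~\ref{null}, $Y$ contains a smooth curve $\gamma$ with $v:=\gamma'(0)\notin Z$. We show that the points $u_i:=\gamma(i\varepsilon)$, $1\le i\le j$, are transverse for small $\varepsilon>0$, which is a contradiction.

The substitution $t\mapsto\gamma(0)+\varepsilon t$ acts invertibly on $\cP_j$. It sends $(\partial_wF)(\,\cdot-u_i)$ to a multiple of $(\partial_wF)(\,\cdot-iv+O(\varepsilon))$. As rank is lower semicontinuous, it suffices to show that $(v,2v,\dots,jv)$ is transverse. Modulo constants,
\[
(\partial_wF)(\,\cdot-iv)=\sum_{l=0}^{j-1}\frac{(-i)^l}{l!}\,\partial_w\partial_v^lF,\qquad1\le i\le j.
\]
The Vandermonde matrix is invertible, so these polynomials span $\bigoplus_{l=0}^{j-1}\{\partial_w\partial_v^lF:w\in\R^k\}$. The sum is direct because the degrees are distinct. Since $v\notin Z$, each $\partial_v^lF$ here is a non-zero form of degree at least $2$. So each summand has dimension at least $r$, by \eqref{gradrank}.
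\end{proof}

Cubes $\tau_1,\dots,\tau_j$ are called transverse if every point of $\tau_1\times\dots\times\tau_j$ is transverse.

\begin{lemma}\label{dichotomy}
For each dyadic $K_1\ge2$ there is a dyadic $K_0\ge K_1$ such that every non-empty family $\mathcal S\subseteq\cD(1/K_0)$ has one of the following properties.
\begin{enumerate}[i)]
\item It contains $j$ transverse cubes.
\item For some dyadic $K\in[K_1,K_0]$, its members lie in at most $K^{k-3r/4}$ cubes of $\cD(1/K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $K_0\to\infty$. Along a subsequence their unions converge in the Hausdorff metric to a compact set $S$. Transversality is an open condition. So if $S^j$ contains a transverse tuple, then i) holds for large $K_0$ in the subsequence.

If it does not, then $S$ lies in an algebraic set of dimension at most $k-r$, by Lemma~\ref{transverse}. Only $O_S(K^{k-r})$ cubes of $\cD(1/K)$ lie within distance $1/K$ of such a set; see \cite{YC}. Fix $K\ge K_1$ for which this number is at most $K^{k-3r/4}$. Then ii) holds for large $K_0$ in the subsequence. Either way we have a contradiction.
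\end{proof}

\subsection{Reductions}
Let $R$ be a large power of $4$, to be chosen later, and put $\kappa:=R^{-2}$. It suffices to prove \eqref{onestep} for Schwartz functions on the Euclidean space $\cP_j$ with Fourier support in the $2\kappa$-neighbourhood of $N(\tau)$. To see this, apply that case to $y\mapsto g_\tau(x+L^\top y)\psi_0(y)$, where $\psi_0\ne0$ is a Schwartz function with Fourier support in the ball of radius $\kappa$. Then integrate in $x\in\R^n$.

Write $g:=g_{Q_0}$ and
\[
\mathsf S(K):=\avg_{\pi\in\cD(1/K)}\|g_\pi\|_p^p,\qquad H:=\avg_{I\in\cD(1/R)}|g_I|^2.
\]
Note that $|g|^2\le H$. Fix a function $\psi$ on $\cP_j$ with Fourier support in the unit ball and $\psi(y)\sim(1+|y|)^{-\dim\cP_j}$. We use orthogonality in the following form. If no point lies in more than a proportion $\epsilon$ of the Fourier supports of the functions $h_\nu$, then
\begin{equation}\label{orth}
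\Big\|\avg_\nu h_\nu\Big\|_2^2\le\epsilon\avg_\nu\|h_\nu\|_2^2.
\end{equation}

\subsection{The broad--narrow estimate}

\begin{lemma}\label{broad}
Let $K_1$ and $K_0$ be as in Lemma~\ref{dichotomy}, and let $R\ge K_0$. Then
\[
\|g\|_p^p\le\sum_{K_1\le K\le K_0}2^pK^{-3r(p-1)/4}\,\mathsf S(K)+C_{F,K_0}R^{-rj}\int H^{p/2}.
\]
\end{lemma}

\begin{proof}
For each $y$ apply Lemma~\ref{dichotomy} to the non-empty family of $\tau\in\cD(1/K_0)$ with $|g_\tau(y)|\ge|g(y)|/2$.

In case ii), every $\pi\in\cD(1/K)$ outside the covering family $\mathcal C$ has $|g_\pi(y)|\le|g(y)|/2$. Hence $|g(y)|\le2K^{-k}\sum_{\pi\in\mathcal C}|g_\pi(y)|$. By H\"older's inequality,
\[
|g(y)|^p\le2^pK^{-3r(p-1)/4}\avg_{\pi\in\cD(1/K)}|g_\pi(y)|^p.
\]
These points contribute the first term.

In case i), we have $|g|^p\le4^jH^{p/2-j}\prod_i|g_{\tau_i}|^2$ at $y$ for some transverse cubes $\tau_1,\dots,\tau_j$. There are $O_{K_0}(1)$ such tuples. So it remains to show, for each of them, that
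\begin{equation}\label{multilinear}
\int H^{p/2-j}\prod_{i=1}^j|g_{\tau_i}|^2\lesssim_{F,K_0}R^{-rj}\int H^{p/2}.
\end{equation}

Tile $\cP_j$ by cubes $B$ of side $R$ and centre $y_B$, and put $\psi_B(y):=\psi((y-y_B)/R)$. The product $\psi_B\prod_ig_{\tau_i}$ is the mean of the functions $\psi_B\prod_ig_{I_i}$ over $I_i\in\cD(1/R)$ with $I_i\subseteq\tau_i$. The Fourier support of such a function lies within $O(1/R)$ of $\sum_iN(u_i)$, for any $u_i\in I_i$. By transversality and compactness,
\[
\Big|\Big\{u\in\tau_1\times\dots\times\tau_j:\Big|\sum_iN(u_i)-\zeta\Big|\lesssim R^{-1}\Big\}\Big|\lesssim_{F,K_0}R^{-rj}
\]
uniformly in $\zeta$. Therefore \eqref{orth} gives
\[
\int_B\prod_{i=1}^j|g_{\tau_i}|^2\lesssim_{F,K_0}R^{-rj}\int H^j\psi_B^2.
\]
Multiply by $\sup_BH^{p/2-j}$, use $H^j\sup_BH^{p/2-j}\le H^{p/2}+\sup_BH^{p/2}$, and sum over $B$. The Fourier support of $H$ lies in a ball of radius $O(1/R)$, so $\sum_B|B|\sup_BH^{p/2}\lesssim\int H^{p/2}$. This proves \eqref{multilinear}.
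\end{proof}

For large $p$ there is a variant with explicit constants.

\begin{lemma}\label{largep}
If $p>2rj^2$, then $\|g\|_p^p\lesssim(\theta R)^{-rj}\int H^{p/2}$.
\end{lemma}

\begin{proof}
Choose a unit vector $v$ with $|F(v)|\gtrsim1$, so that $|\partial_v^lF|\gtrsim1$ for $0\le l\le j-1$. The functional $P\mapsto\partial_w\partial_v^lP(0)$ on $\cP_j$ sends $N(u)$ to $(\partial_w\partial_v^lF)(-u)$, a form of degree $j-l$ in $u$. By \eqref{gradrank}, for each $l$ there are $r$ vectors $w$ of length $O(1/\theta)$ for which these forms are orthonormal. We obtain a surjection $\Pi\colon\cP_j\to\R^{rj}$ of norm $O(1/\theta)$, such that the components of $\Pi N$ are orthonormal polynomials of degree at most $j$ without constant term.

Put $\mathcal Ea(y):=\int_{Q_0}e^{i\inn{y}{\Pi N(u)}}a(u)\ud u$. The van der Corput lemma for polynomial phases \cite{SW} gives $|\mathcal E1(y)|\lesssim(1+|y|)^{-1/j}$, and hence $\|\mathcal E1\|_{p/2}\lesssim1$. Young's inequality for $\mathcal E\mathcal E^*$ now gives $\|\mathcal Ea\|_p\lesssim\|a\|_2$.

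Fix $x\in\cP_j$. For $u\in I\in\cD(1/R)$ and $y\in\R^{rj}$ define $a_y(u):=e^{-i\inn{y}{\Pi N(u)}}g_I(x+\Pi^\top y)$. Then
\[
g(x+\Pi^\top y)=\mathcal Ea_y(y),\qquad\|a_y\|_2^2=H(x+\Pi^\top y).
\]
The function $y\mapsto a_y(u)$ has frequencies of size $O(1/(\theta R))$. So $a_y=\int\Phi(y-z)a_z\ud z$ for a kernel with $\|\Phi\|_1\lesssim1$ and $\|\Phi\|_\infty\lesssim(\theta R)^{-rj}$. It follows that
\[
\int|g(x+\Pi^\top y)|^p\ud y\lesssim\iint|\Phi(y-z)||\mathcal Ea_z(y)|^p\ud y\ud z\lesssim(\theta R)^{-rj}\int H(x+\Pi^\top z)^{p/2}\ud z.
\]
Integrate over $x\in\ker\Pi$.
\end{proof}

\subsection{The high--low estimate}

\begin{lemma}\label{highlow}
For large $R$ we have $\int H^{p/2}\lesssim R^{-1/2}\,\mathsf S(R)+\theta^{-rp/2}R^{-rp/4}\,\mathsf S(R^{3/2})$.
\end{lemma}

\begin{proof}
Let $h_I^{\mathrm{lo}}$ be obtained from $|g_I|^2$ by applying the multiplier $\eta(R^{3/2}|\zeta|)$, and put $h_I^{\mathrm{hi}}:=|g_I|^2-h_I^{\mathrm{lo}}$.
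\smallskip

\noindent\emph{The low part.} Let $W$ be the $L^1$-normalisation of $\psi(R^{-3/2}\,\cdot)^2$, so that $|h_I^{\mathrm{lo}}|\lesssim|g_I|^2*W$. The function $g_I\,\psi(R^{-3/2}(y-\cdot))$ is the mean of the corresponding functions for the subcubes $I'\in\cD(R^{-3/2})$ of $I$. Their Fourier supports lie within $O(R^{-3/2})$ of $N(I')$.

The component of $N(u)$ of degree $j$ is $-\partial_uF$. So, by \eqref{gradrank}, no point lies in more than a proportion $O(\theta^{-r}R^{-r/2})$ of these supports. By \eqref{orth},
\[
|h_I^{\mathrm{lo}}|\lesssim\theta^{-r}R^{-r/2}\avg_{I'\subseteq I}|g_{I'}|^2*W.
\]
Hence $\int|\avg_Ih_I^{\mathrm{lo}}|^{p/2}\lesssim\theta^{-rp/2}R^{-rp/4}\,\mathsf S(R^{3/2})$.
\smallskip

\noindent\emph{The high part.} Write $\zeta_l$ for the component of degree $l$ of $\zeta\in\cP_j$, and $u_I$ for the centre of $I$. A point in the Fourier support of $|g_I|^2$ has the form $\zeta=N(u)-N(u')+O(R^{-2})$ with $u,u'\in I$. By Taylor's theorem,
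\[
\zeta=-(\partial_{u-u'}F)(\,\cdot-u_I)+O(R^{-2}).
\]
The component of degree $j$ is $\zeta_j=-\partial_{u-u'}F+O(R^{-2})$, and so $\zeta=\zeta_j(\,\cdot-u_I)+O(R^{-2})$. On the Fourier support of $h_I^{\mathrm{hi}}$ we also have $|\zeta|\ge R^{-3/2}$. Since $j\ge2$, we conclude that on this support
\[
|\zeta_{j-1}+\partial_{u_I}\zeta_j|\lesssim R^{-2}\qquad\text{and}\qquad|\zeta_j|\gtrsim R^{-3/2}.
\]
Consequently, for a large constant $C$, the function $h_I^{\mathrm{hi}}$ is fixed by the operator $T_I$ with multiplier
\[
\eta\big(C^{-1}R^2|\zeta_{j-1}+\partial_{u_I}\zeta_j|\big)\big(1-\eta(CR^{3/2}|\zeta_j|)\big).
\]

The $T_I$ are uniformly bounded on $L^\infty$. The linear map $u\mapsto\partial_u\zeta_j$ has norm $\gtrsim|\zeta_j|$. So for fixed $\zeta$ the multiplier vanishes unless $u_I$ lies in a slab of width $O(R^{-1/2})$. By \eqref{orth} and interpolation between $L^2$ and $L^\infty$,
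\[
\Big\|\avg_IT_Ih_I\Big\|_q^q\lesssim R^{-1/2}\avg_I\|h_I\|_q^q,\qquad2\le q<\infty,
\]
for arbitrary $h_I$. Take $q=p/2$ and $h_I=h_I^{\mathrm{hi}}$. Since $\|h_I^{\mathrm{hi}}\|_{p/2}\lesssim\|g_I\|_p^2$, we obtain $\int|\avg_Ih_I^{\mathrm{hi}}|^{p/2}\lesssim R^{-1/2}\,\mathsf S(R)$.
\end{proof}

\subsection{Proof of Theorem~\ref{decoupling}}
By Lemmas~\ref{broad} and~\ref{highlow},
\begin{equation}\label{final}
\|g\|_p^p\le\sum_{K_1\le K\le K_0}2^pK^{-3r(p-1)/4}\,\mathsf S(K)+C_1R^{-rj-1/2}\,\mathsf S(R)+C_1R^{-rj-rp/4}\,\mathsf S(R^{3/2}),
\end{equation}
where $C_1$ is independent of $R$. Since $j\ge2$ and $p>2j$, we can fix $\beta$ with
\[
rj<\beta<\min\Big\{\frac{3r(p-1)}4,\ rj+\frac12,\ \frac23\Big(rj+\frac{rp}4\Big)\Big\}.
\]
Choose $K_1$ so large that the sum of $2^pK^{\beta-3r(p-1)/4}$ over dyadic $K\ge K_1$ is at most $\frac13$. This determines $K_0$ and $C_1$. Then choose $R$ so large that $C_1R^{\beta-rj-1/2}$ and $C_1R^{3\beta/2-rj-rp/4}$ are at most $\frac13$. Now \eqref{final} is \eqref{onestep}, with $\sum_Kc_KK^\beta\le1$.

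So far $\kappa=R^{-2}$ depends on $F$. If \eqref{onestep} holds for $F$ and $\kappa$, then it holds with the same weights for all forms close to $F$ and every dyadic $\kappa'\le\kappa/2$. The $\theta$-admissible forms of norm $1$ form a compact set, so a single $\kappa(\theta)$ serves for all of them.

Finally, suppose $p>2rj^2$ and use Lemma~\ref{largep} in place of Lemma~\ref{broad}. Then \eqref{final} holds without the first sum and with $C_1\lesssim\theta^{-C}$. We may therefore take $R\lesssim\theta^{-C'}$. \qed

\section{Analytic submanifolds}\label{sec:analytic}

\begin{proof}[Proof of Theorem~\ref{analytic}]
Off a proper analytic subset $\Sigma_0$ of $U$, the map $\Gamma$ is regular of some order $d$. Let $X\subset U$ be a finite union of cubes whose interior contains $\supp\chi$. For $t\in X\setminus\Sigma_0$ let $\theta(t)$ be the largest $\theta\in(0,1]$ with the following two properties, or $0$ if there is none:
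\begin{itemize}
\item every element of $\cF_2(t)$ is $\theta$-admissible;
\item the inverses of the isomorphisms $V_j(t)\to\cF_j(t)$ have norm at most $1/\theta$.
\end{itemize}
This is a continuous function on $X\setminus\Sigma_0$, and it is a semialgebraic function of the $d$-jet of $\Gamma$. The set $\Sigma:=(X\cap\Sigma_0)\cup\{\theta=0\}$ is compact, subanalytic and null. If it is empty, Theorem~\ref{main} applies. Otherwise, the \L ojasiewicz inequality and the standard volume bound for neighbourhoods of subanalytic sets \cite{DM,YC} give
\[
\theta(t)\gtrsim\dist(t,\Sigma)^C,\qquad|\{t\in X:\dist(t,\Sigma)\le\varepsilon\}|\lesssim\varepsilon.
\]

Off $\Sigma$, write $\chi=\sum_{l\ge0}\chi_l$, where $\chi_l$ is supported in $\{\dist(t,\Sigma)\sim2^{-l}\}$ and $|\partial^\alpha\chi_l|\lesssim_\alpha2^{l|\alpha|}$. Let $A_l$ be the average with density $\chi_l$. Then
\begin{equation}\label{small}
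\|P_\lambda A_l\|_{L^\infty\to L^\infty}\lesssim2^{-l}.
\end{equation}
We claim that, with $p_0:=2kd^2$,
\begin{equation}\label{poly}
\|P_\lambda A_l\|_{L^{p_0}\to L^{p_0}}\lesssim2^{Cl}\lambda^{-r/p_0}.
\end{equation}
Interpolating between \eqref{small} and \eqref{poly} and summing in $l$ gives \eqref{dyadic} for large $p$. The theorem then follows from Proposition~\ref{endpoint}.

To prove \eqref{poly}, split $\chi_l$ by a smooth partition of unity into pieces supported in cubes $s+\rho[-1,1]^k$. Here $\rho:=c2^{-Ml}$, with $c$ small and $M$ large. On the doubled cubes $\theta(t)\gtrsim2^{-Cl}$, with $C$ independent of $M$. For each piece choose a basis of vectors $\xi_i\in V_{j_i}(s)$ whose forms $F_i\in\cF_{j_i}(s)$ are orthonormal. Then $|\xi_i|\lesssim2^{Cl}$. Define $\tilde\Gamma$ by
\[
\tilde\Gamma_i(t):=\rho^{-j_i}\big(\phi_{\xi_i}(s+\rho t)-\phi_{\xi_i}(s)\big).
\]
In every $C^m([-2,2]^k)$ we have $\tilde\Gamma_i=F_i+O_m(2^{Cl}\rho)$, and the error tends to $0$ as $l\to\infty$.

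There are finitely many pieces for each $l$. So the family of all the maps $\tilde\Gamma$ has compact closure. By Lemma~\ref{cartan}, each limit point is an orthonormal homogeneous basis of a space which is translation invariant modulo constants and has the same graded dimensions as $\bigoplus_j\cF_j(s)$. As in Lemma~\ref{rescale}, the closure is therefore a model class.

Each $\tilde\Gamma$ is $\theta$-admissible with $\theta\gtrsim2^{-Cl}$, and the rescaled densities lie in a bounded set. Theorem~\ref{multiplier} bounds the rescaled average at frequency $\tilde\lambda\ge1$ by $O(2^{Cl}\tilde\lambda^{-r/p_0})$ on $L^{p_0}$. The linear map relating $\tilde\Gamma$ to $\Gamma$ and its inverse have norm $O(2^{Cl})$, where $C$ may now depend on $M$. So only $\tilde\lambda\gtrsim2^{-Cl}\lambda$ contribute, and if $\lambda\lesssim2^{Cl}$ the trivial bound suffices. Summing over dyadic $\tilde\lambda$ and over the $O(2^{Cl})$ pieces gives \eqref{poly}.
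\end{proof}

\appendix

\section{From frequency localised estimates to Sobolev bounds}

\begin{proposition}\label{endpoint}
Suppose \eqref{dyadic} holds with exponent $p_0\ge2$. Then $A_\Gamma\colon L^p\to L^p_{r/p}$ for $2p_0-2<p<\infty$. If $r=k$, the same holds for $p_0<p<\infty$.
\end{proposition}

\begin{proof}
We use Triebel--Lizorkin spaces. By duality, $A_\Gamma$ maps $F^0_{p_0',p_0'}$ to $F^{r/p_0}_{p_0',p_0'}$. Being convolution with a finite measure, it is also bounded on $F^0_{1,q}$ for $1\le q<\infty$. If $p>2p_0-2$, there is such a $q$ with
\[
\frac12=\frac{p_0}{p}\cdot\frac1{p_0'}+\Big(1-\frac{p_0}p\Big)\frac1q.
\]
Complex interpolation \cite[\S2.4.7]{Triebel} shows that $A_\Gamma$ maps $F^0_{p',2}=L^{p'}$ to $F^{r/p}_{p',2}=L^{p'}_{r/p}$. The first claim follows by duality.

For the second claim we argue as in \cite[Appendix A]{BGHS}, using the following case of \cite[Theorem 1.1]{PRS}. Let $0<a<n$ and $1<p_0<p<\infty$. For $l\ge1$ let $T_l$ be convolution with a bounded continuous kernel $K_l$, and assume:
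\begin{itemize}
\item $\|T_l\|_{L^q\to L^q}\lesssim2^{-la/q}$ for $q=p_0$ and $q=p$;
\item for each cube $Q$ there is a set $E_Q$ of measure $O(\max\{|Q|^{1-a/n},|Q|\})$ such that $K_l(x-y)=0$ whenever $x\in Q$, $y\notin E_Q$ and $2^l\,\mathrm{diam}\,Q\ge1$.
\end{itemize}
Then for any Schwartz function $\Phi$, with $\Phi_l:=2^{ln}\Phi(2^l\,\cdot)$,
\[
\Big\|\Big(\sum_l|2^{la/p}\Phi_l*T_lf_l|^2\Big)^{1/2}\Big\|_p\lesssim\Big(\sum_l\|f_l\|_p^p\Big)^{1/p}.
\]

Take $a:=k$ and $K_l:=2^{ln}\upsilon(2^l\,\cdot)*\mu$. Here $\upsilon\in C_c^\infty$ is chosen so that $\hat\upsilon$ vanishes to order $2k$ at the origin and has no zero on the support of the multiplier of $P_1$. The norm bounds follow from \eqref{dyadic} and interpolation with $L^\infty$. For $E_Q$ take the $C\,\mathrm{diam}\,Q$-neighbourhood of $x_Q-\supp\mu$, where $x_Q$ is the centre of $Q$.

Choose $\Phi$ so that $\Phi_l*T_l=P_{2^l}A_\Gamma$, and let $f_l$ be a slightly wider Littlewood--Paley piece of $f$. Then $\sum_l\|f_l\|_p^p\lesssim\|f\|_p^p$, and the Littlewood--Paley inequality completes the proof.
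\end{proof}

\end{document}
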